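\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{mainthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\cH{\mathcal H}
\def\cB{\mathcal B}
\def\cD{\mathcal D}
\def\cO{\mathcal O}
\def\eps{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title{On scalar-flat K\"ahler metrics and resolutions of Fano type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove an existence and uniqueness theorem for complete scalar-flat K\"ahler metrics which needs neither symmetry nor a small parameter. If $M$ is a resolution of Fano type of a Calabi--Yau cone, then every compactly supported K\"ahler class on $M$ contains exactly one asymptotically conical scalar-flat K\"ahler metric. This gives ALE metrics in all K\"ahler classes on the minimal resolution of any surface quotient singularity, on the blowup of $\C^n$ at any finite set, and on every projective toric resolution of an isolated cyclic quotient singularity. The main new estimate bounds the scale at which a solution becomes conical. Inside that scale the estimates of Chen--Cheng apply.
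\end{abstract}

\maketitle

\section{Introduction}

On compact K\"ahler manifolds, the existence problem for Calabi's extremal metrics \cite{Ca} was transformed by the work of Chen and Cheng \cite{CC1, CC2}. They estimated metrics of constant scalar curvature in terms of their entropy, and deduced existence from properness of the $\mathcal K$-energy. He \cite{He} carried this over to extremal metrics. For polarized manifolds, properness has since been translated into algebraic geometry by Boucksom--Jonsson \cite{BJ}, Darvas--Zhang \cite{DZ} and Trusiani \cite{Tr}, and Liu \cite{Liu} has shown that K-polystability alone does not suffice.

Much less is known about the noncompact metrics which describe how extremal metrics degenerate. The basic ones are the asymptotically locally Euclidean (ALE) scalar-flat K\"ahler metrics. They appear as bubbles, and their existence is the hypothesis of the desingularization theorem of Arezzo--Pacard \cite{AP}. This paper is about Calabi's problem for such metrics, and more generally for asymptotically conical ones.

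Let $(Y,\omega_0=\sqrt{-1}\partial\bar\partial r^2)$ be a Calabi--Yau cone, that is, a Ricci-flat K\"ahler cone over a compact connected manifold, of complex dimension $n\geq2$ and with its vertex $o$ included. The main example is $\C^n/\Gamma$, where $\Gamma\subset U(n)$ is finite and acts freely on the unit sphere. By a \emph{resolution} we mean a projective bimeromorphic morphism $\pi:M\to Y$ from a complex manifold, whose exceptional set $E$ lies over a finite set $\Sigma=\pi(E)$ containing $o$. (When $Y=\C^n$, we put the origin at one of the points that are blown up.) A K\"ahler class is \emph{compactly supported} if it lies in the image of $H^2_c(M,\R)$. For $Y=\C^n/\Gamma$ this always holds. When the problem reduces to a Monge--Amp\`ere equation, it was solved by Kronheimer \cite{Kr}, Joyce \cite{Jo} and van Coevering \cite{vC1}; see also \cite{CH}.

\begin{mainthm}[Kronheimer, Joyce, van Coevering]\label{old}
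If $\pi$ is crepant, every compactly supported K\"ahler class on $M$ contains a Ricci-flat K\"ahler metric asymptotic to $\omega_0$.
\end{mainthm}

Most singularities have no crepant resolution, and then one faces the fourth order scalar-flat equation. Many solutions have been found by using symmetry: those of Burns, LeBrun \cite{L1} and Simanca \cite{Si} on line bundles, those of LeBrun \cite{L2} on blowups of $\C^2$ at collinear points, those of Calderbank--Singer \cite{CS} on toric surfaces, and the orbifold metrics of Apostolov--Rollin \cite{AR}. Gluing gives further examples, in K\"ahler classes close to the boundary of the K\"ahler cone. In this way Lock--Viaclovsky \cite{LV} obtained some metrics on the minimal resolution of every $\C^2/\Gamma$. The closest earlier work is that of Han--Viaclovsky \cite{HV}. They proved a compactness theorem for minimal ALE surfaces under a noncollapsing assumption, and deduced global existence results for several infinite families of groups.

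We say that $\pi$ is of \emph{Fano type} if there is an effective $\Q$-divisor $\Delta$ on a neighbourhood of $E$ such that the pair $(M,\Delta)$ is klt there and $-(K_M+\Delta)$ is $\pi$-ample. Crepant resolutions are of Fano type. We prove the following.

\begin{mainthm}\label{main1}
Let $\pi:M\to Y$ be a resolution of Fano type of a Calabi--Yau cone of dimension $n\geq2$. Then every compactly supported K\"ahler class on $M$ contains a complete scalar-flat K\"ahler metric $\omega_*$ with
\[
|\nabla^k(\omega_*-\omega_0)|=O(r^{2-2n+\eps-k})\qquad\text{for all }k\geq0,\ \eps>0.
\]
It is the only scalar-flat K\"ahler metric of the form $\omega_*+\sqrt{-1}\partial\bar\partial\phi$ such that, for some $\gamma<1$, we have $|\nabla^k\phi|=O(r^{\gamma-k})$ for all $k$.
\end{mainthm}

The hypothesis does not involve the K\"ahler class, and it is easy to check.

\begin{mainthm}\label{main2}
Every K\"ahler class on each of the following manifolds contains an ALE scalar-flat K\"ahler metric, unique in the sense of Theorem \ref{main1}:
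\begin{enumerate}
\item the minimal resolution of $\C^2/\Gamma$, for any finite $\Gamma\subset U(2)$ acting freely on $S^3$;
\item the blowup of $\C^n$, $n\geq2$, at any finite set of distinct points;
\item any projective toric resolution of an isolated cyclic quotient singularity $\C^n/\Gamma$, $n\geq2$.
\end{enumerate}
In (1) and (2) the volumes of the exceptional divisors can be prescribed arbitrarily.
\end{mainthm}

To our knowledge, (1) was open for general noncyclic groups, (2) for arbitrary positions and sizes, and (3) in general for $n\geq3$.

\begin{rmk}
The Fano type condition is borrowed from Boucksom--Jonsson--Trusiani \cite{BJT}, who showed that properness of the $\mathcal K$-energy passes from a compact singular space to such a resolution. Theorem \ref{main1} supplies the local models for that situation. We do not claim that the condition is necessary. In dimension two there are also ALE K\"ahler surfaces whose complex structure is not standard at infinity, and these are not treated here. In higher dimensions this phenomenon does not occur \cite{HL}.
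\end{rmk}

We describe the proof. As in \cite{CC1}, we write the equation as a system for the potential $\phi$ and the logarithm $F$ of the volume ratio. The divisor $\Delta$ bounds $F$ from above through the maximum principle, and this replaces properness. The new difficulty is that each solution is close to the cone only outside some radius $R$, over which we have no control. We bound $R$ by blowing down. The key point is that, after subtracting a fixed function, $F$ is a potential of the canonical divisor, so the total mass of its Laplacian is bounded by a \emph{cohomological} constant. (The same constant underlies the mass formula of Hein--LeBrun \cite{HL}.) At scale $R$ this constant is small by a power of $R$. The Fano type condition, in turn, keeps all losses below that power. Hence no volume can hide at the vertex and the blowdown is trivial. Existence and uniqueness then both follow from a degree argument.

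\section{Preliminaries}

We write $dd^c=\sqrt{-1}\partial\bar\partial$, $\omega_\phi=\omega+dd^c\phi$ and $\Delta_\phi=\tr_\phi dd^c$. The Laplacian of $\omega_0$ is $\Delta_0$. We abbreviate plurisubharmonic to psh.

The cone $Y$ is a normal affine variety \cite{vC2}. Its dilations $\delta_s$, for which $r\circ\delta_s=sr$, are biholomorphic, and $\log r$ is psh. We put $B_s=\{r<s\}\subset Y$. The link has positive Ricci curvature, hence finite fundamental group. So $\mu_0=\omega_0^n$ equals $|\Omega|^{2/m}$ for a nowhere vanishing holomorphic $m$-canonical form $\Omega$ on $Y\setminus\{o\}$. Since $\mu_0$ has finite mass near $o$, the variety $Y$ is klt. In particular its singularity is rational, and $H^1(M,\cO_M)=0$.

\subsection{The background metric}
We identify $M\setminus E$ with $Y\setminus\Sigma$. Let $E_j$ be the divisorial components of $E$. Let $s_j$ be their defining sections, with Hermitian metrics such that $|s_j|=1$ outside a compact set.

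\begin{lemma}\label{background}
Every compactly supported K\"ahler class contains a K\"ahler form $\omega$ such that $\omega=dd^cP$ on $M\setminus E$, where $P=r^2$ outside a compact set and $P-\sum a_j\log|s_j|^2$ is smooth on $M$. Moreover $a_j>0$ and $E=\bigcup E_j$.
\end{lemma}

\begin{proof}
Let $\omega_1$ be a K\"ahler form in the class. The group $H^2(Y\setminus\Sigma,\R)$ restricts isomorphically to the end, so $[\omega_1]$ vanishes on $M\setminus E$. It is therefore a combination of the classes of the $E_j$. Since $H^1(M,\cO_M)=0$, we get $\omega_1+2\pi\sum a_j[E_j]=dd^cP_1$.

Choose $r_1$ with $\Sigma\subset B_{r_1/2}$. Let $q_A$ be a regularized maximum of $Ar$ and $r^2$, minus $Ar_1$. For large $A$ we have $q_A<P_1$ on $\{r=r_1/2\}$ and $q_A>P_1$ on $\{r=2r_1\}$. A regularized maximum on the annulus in between joins $P_1$ to $q_A$. Adding a constant gives $P$.

Since $Y$ is normal, $P$ extends to a psh function on $Y$. Hence $a_j\geq0$, and $P$ is constant on the fibres of $\pi$. If it were finite on a fibre over $\Sigma$, then $\omega$ would restrict to zero on that fibre, which has positive dimension. So $P=-\infty$ on $E$, and the last assertion follows.
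\end{proof}

We fix such an $\omega$. Its Ricci form $\rho$ has compact support. Define $\zeta$ by $\mu_0=e^\zeta\omega^n$. Then
\begin{equation}\label{zeta}
\zeta=\sum b_j\log|s_j|^2+\zeta_0,\qquad dd^c\zeta=\rho+2\pi\sum b_j[E_j],
\end{equation}
where $\zeta_0\in C^\infty_c(M)$ and the $b_j$ are the discrepancies. As $Y$ is klt, $e^\zeta\in L^q_{loc}(M)$ for some $q>1$.

We also need a version of $P$ with logarithmic growth. Take $x_0>0$ so large that $P=r^2$ on $\{P\geq x_0\}$. Let $h$ be smooth and increasing, with $h(x)=x$ for $x\leq x_0$, such that $y\mapsto h(e^y)$ is convex, and affine for large $y$. Put $\ell=h(P)$. Then $\ell$ is psh and equals $P$ near $E$. The form $\kappa=dd^c\ell$ on $M\setminus E$ extends to a smooth semipositive form on $M$, with $|\kappa|=O(r^{-2})$. We fix $r_0$ with $\Sigma\subset B_{r_0}$, such that on $\{r\geq r_0\}$ we have $P=r^2$, $|s_j|=1$, $\zeta=0$, and $\ell$ is an affine function of $\log r$.

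\begin{lemma}\label{compactify}
Embed $Y$ in $\C^N$. There are a compact complex manifold $\overline M\supset M$ and a holomorphic map $\Pi:\overline M\to\mathbb P^N$ extending $\pi$, such that for every $s$ some K\"ahler form on $\overline M$ equals $\omega$ on $\{r\leq s\}$.
\end{lemma}

\begin{proof}
Take the closure of $Y$ in $\mathbb P^N$, replace $Y$ by $M$, and resolve the singularities at infinity by blowups. Choose $s_2>s_1>\max(s,r_0)$ and $b$ such that $\log(1+|z|^2)-b$ is negative on $\{r=s_1\}$ and positive on $\{r=s_2\}$. For large $A$, a regularized maximum of $r^2$ and $A(\log(1+|z|^2)-b)$ joins $\omega$ to $A\Pi^*\omega_{FS}$. The resulting form is positive on $M$. The blowups at infinity have a relatively ample exceptional divisor. Adding a small multiple of a suitable curvature form of this divisor, supported near infinity, gives a K\"ahler form.
\end{proof}

\subsection{Resolutions of Fano type}
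The hypothesis of Theorem \ref{main1} is used only through the next lemma.

\begin{lemma}\label{psi}
If $\pi$ is of Fano type, there is a quasi-psh function $\psi$ on $M$ such that
\begin{enumerate}
\item $\rho+dd^c\psi\geq0$;
\item $e^{-\psi}\in L^q_{loc}(M)$ for some $q>1$;
\item outside a compact set, $\psi$ is a nondecreasing affine function of $\log r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Near $E$, the class $-(K_M+\Delta)$ has a smooth metric of positive curvature. Together with the singular metric defined by $\Delta$, it gives a function $\psi_1$ satisfying (1) and (2) near the closure of a bounded neighbourhood $U$ of $E$. Choose $A>0$ with $Aa_j>|b_j|$ for all $j$. By \eqref{zeta}, the function $\psi_2=A\ell-\zeta+A'$ satisfies (1) on $M$. For large $A'$ we have $\psi_2>\psi_1$ near $\partial U$. Put $\psi=\max(\psi_1,\psi_2)$ on $U$ and $\psi=\psi_2$ elsewhere.
\end{proof}

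Here are the examples needed for Theorem \ref{main2}. If all $b_j\leq0$, choose a $\pi$-ample $\Q$-divisor $-\sum c_jE_j$ with $c_j>0$, and take $\Delta=\sum(\eps c_j-b_j)E_j$ with $\eps>0$ small. This covers crepant resolutions and minimal resolutions of surface quotient singularities. For the blowup of $\C^n$ at distinct points, take $\Delta=0$. For a projective toric resolution with invariant divisors $D_i$, choose a $\pi$-ample divisor $\sum d_iD_i$ with all $d_i>0$, and take $\Delta=\sum(1-\eps d_i)D_i$. In the cases (1) and (2) of Theorem \ref{main2}, any positive volumes of the $E_j$ define a $\pi$-ample real class, which is K\"ahler because $Y$ is affine. So Theorem \ref{main2} follows from Theorem \ref{main1}.

\subsection{Weighted spaces}
Let $C^{k,\alpha}_\beta$ be the usual weighted H\"older space of functions or tensors with $|\nabla^ju|=O(r^{\beta-j})$ for $j\leq k$. By the Lichnerowicz eigenvalue estimate on the link, the only degrees of homogeneous harmonic functions on $Y$ in the interval $(1-2n,1)$ are $0$ and $2-2n$. The linear theory \cite{LM}, \cite[Theorem 2.11]{CH} then gives the following.

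\begin{lemma}\label{linear}
Let $\omega'$ be a K\"ahler form with $\omega'-\omega\in C^{k,\alpha}_{-\tau}$, $\tau>0$. Its Laplacian is an isomorphism
\begin{enumerate}
\item from $C^{k+2,\alpha}_\beta/\R$ onto $C^{k,\alpha}_{\beta-2}$, if $0<\beta<1$;
\item from $C^{k+2,\alpha}_\beta$ onto $C^{k,\alpha}_{\beta-2}$, if $2-2n<\beta<0$;
\item from $C^{k+2,\alpha}_\beta$ onto the functions in $C^{k,\alpha}_{\beta-2}$ of integral zero, if $1-2n<\beta<2-2n$.
\end{enumerate}
\end{lemma}

Applying (1) and (2) after a cutoff, we obtain a statement on the end of the cone.
\begin{equation}\label{improve}
\begin{minipage}{0.85\textwidth}
Let $0<\gamma<1$ and $2-2n<\beta<\gamma$, $\beta\neq0$. If $u\in C^{k+2,\alpha}_\gamma$ and $\Delta_0u\in C^{k,\alpha}_{\beta-2}$ on $\{r\geq a\}$, then $u-c\in C^{k+2,\alpha}_\beta$ on $\{r\geq a\}$ for some constant $c$, with the corresponding bounds.
\end{minipage}
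\end{equation}

\section{Scalar-flat metrics and Fano type}

In this section we prove Theorem \ref{main1}. Fix $\alpha,\gamma\in(0,1)$, put $\gamma'=\gamma/2$, and let
\[
\cH=\{\phi\in C^{4,\alpha}_\gamma/\R:\ \omega_\phi>0\}.
\]
Since $\gamma$ is arbitrary, it is enough to prove the following.

\begin{thm}\label{main3}
If $\pi$ is of Fano type, there is exactly one $\phi\in\cH$ such that $\omega_\phi$ is scalar-flat. It is smooth, and $\omega_\phi-\omega\in C^\infty_{-\beta}$ for all $\beta<2n-2$.
\end{thm}

\subsection{Known a priori estimates}
The first estimate is the one on which \cite{CC2, He} rest; see \cite[Theorem 3.1]{CC2} in the numbering of the arXiv version.

\begin{thm}[Chen--Cheng]\label{cc}
Let $(\overline M,\overline\omega)$ be a compact K\"ahler manifold. Suppose that $\overline\omega_\phi^n=e^F\overline\omega^n$ and $\Delta_\phi F=f+\tr_\phi\eta$, with $f$ a smooth function and $\eta$ a smooth real $(1,1)$-form. Then $C^{-1}\overline\omega\leq\overline\omega_\phi\leq C\overline\omega$. The constant $C$ depends only on $(\overline M,\overline\omega)$ and on upper bounds for $\sup|f|$, $\sup|\eta|$ and $\int Fe^F\overline\omega^n$.
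\end{thm}

We also use two interior estimates. Part (1) below is from \cite{CX}, and part (2) is from the section on local estimates in \cite{CC1} (Section 6 of the arXiv version).

\begin{thm}[Cheng--Xu, Chen--Cheng]\label{local}
Let $u$ be smooth and strictly psh on the unit ball of $\C^n$, and put $F=\log\det(u_{j\bar k})$.
\begin{enumerate}
\item Let $u_0$ be smooth and strictly psh near the closed ball, with $\det((u_0)_{j\bar k})=1$, and let $p<\infty$. There are $\delta,C>0$, depending only on $u_0$ and $p$, such that $|u-u_0|\leq\delta$ and $|F|\leq\delta$ imply $\|u\|_{W^{2,p}}\leq C$ on the ball of radius $1/2$.
\item Suppose that $u^{j\bar k}F_{j\bar k}=0$ and $p>3n(n-1)$. Then the traces of $(u_{j\bar k})$ and of its inverse are bounded on the ball of radius $1/2$ in terms of their $L^p$ norms on the unit ball.
\end{enumerate}
\end{thm}

Once the metric is bounded above and below, our equations give interior bounds of all orders. Indeed $F$ is H\"older continuous by the Krylov--Safonov estimate, the potential is then $C^{2,\alpha}$ by \cite{W}, and Schauder theory does the rest.

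Finally we need a form of Ko\l odziej's estimate \cite{Ko} on the cone.

\begin{lemma}\label{kol}
Let $p>1$ and $s>0$. For every $0\leq g\in L^p(B_s,\mu_0)$ there is a psh function $w$ on $B_s\setminus\{o\}$ with
\[
(dd^cw)^n\geq g\mu_0,\qquad -C\|g\|_{L^p}^{1/n}\leq w\leq0,
\]
where $C$ does not depend on $g$.
\end{lemma}

\begin{proof}
By scaling, assume $\|g\|_{L^p}=1$. Extend $g$ by zero and fix a smooth volume form $dV$ on $\overline M$. By H\"older's inequality, the density of $g\mu_0+dV$ is bounded in $L^q(dV)$ for some $q>1$. The form $\Pi^*\omega_{FS}$ is semipositive and has positive volume. By \cite[Theorem 2.1]{EGZ}, the equation $(\Pi^*\omega_{FS}+dd^cv)^n=c(g\mu_0+dV)$ has a solution with $|v|\leq C$. The normalizing constant $c$ is bounded above and below. Take $w=c^{-1/n}(v+\log(1+|z|^2))-C$. Being bounded, it extends across the smooth points of $\Sigma$.
\end{proof}

\subsection{Fano type implies existence}
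For $t\in[0,1]$ and $\phi\in\cH$ we consider the system
\begin{equation}\label{path}
\omega_\phi^n=e^F\omega^n,\qquad \Delta_\phi F=t\,\tr_\phi\rho .
\end{equation}
It says that the scalar curvature of $\omega_\phi$ is $(1-t)\tr_\phi\rho$. At $t=0$ it is solved by $\phi=0$. The form $\rho$ has no sign, so the path need not be open. We will use degree theory instead, and therefore we must estimate all solutions.

\subsubsection{The end}
On $\{r\geq r_0\}$ the system reads
\begin{equation}\label{end}
\Delta_\phi F=0,\qquad \Delta_0\phi=F+Q(dd^c\phi),
\end{equation}
where $Q$ is smooth and vanishes to second order at $0$.

\begin{lemma}\label{decay}
A solution of \eqref{path} is smooth, and $F$ and $\omega_\phi-\omega$ lie in $C^\infty_{-\beta}$ for all $\beta<2n-2$.
\end{lemma}

\begin{proof}
Schauder estimates on rescaled annuli give $\phi\in C^\infty_\gamma$. For $0<\beta<2n-2$, the function $r^{-\beta}$ is $\Delta_\phi$-superharmonic for large $r$. Since $F\to0$ at infinity, the maximum principle gives $F\in C^\infty_{-\beta}$. Now apply \eqref{improve} finitely many times to the second equation in \eqref{end}.
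\end{proof}

To measure the scale at which a solution becomes conical, put
\[
[\phi]_s=\inf_{c\in\R}\|\phi\circ\delta_s-c\|_{C^{4,\alpha}(\{1\leq r\leq2\})},\qquad
N_R(\phi)=R^{\gamma-2}\sup_{s\geq R}s^{-\gamma}[\phi]_s\qquad(R\geq r_0).
\]
For fixed $\phi\in\cH$ we have $N_R(\phi)\to0$ as $R\to\infty$. Given $R$, we set
\[
\tilde\phi=R^{-2}\phi\circ\delta_R,\qquad \tilde F=F\circ\delta_R,\qquad\tilde\omega=\omega_0+dd^c\tilde\phi\qquad\text{on }\{r\geq r_0/R\}.
\]
Then $N_R(\phi)=\sup_{s\geq1}s^{-\gamma}[\tilde\phi]_s$. We normalize $\phi$ so that $\tilde\phi$ vanishes at some point of $\{r=1\}$.

\begin{lemma}\label{exterior}
There is $\eps_0>0$ with the following property. Let $\phi$ solve \eqref{path}, with $N_R(\phi)\leq\eps_0$. Then $\frac12\omega_0\leq\tilde\omega\leq2\omega_0$ on $\{r\geq1\}$. For every $k$ and $a>1$, the norms of $\tilde\phi$ in $C^k_{\gamma'}(\{r\geq a\})$ and of $\tilde F$ in $C^k_{\gamma'-2}(\{r\geq a\})$ are bounded independently of $\phi$, $t$ and $R$.
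\end{lemma}

\begin{proof}
Summing over dyadic annuli bounds $\tilde\phi$ by $C\eps_0$ in $C^{4,\alpha}_\gamma(\{r\geq1\})$. The pair $(\tilde\phi,\tilde F)$ satisfies \eqref{end}, so Schauder estimates bound $\tilde\phi$ in $C^k_\gamma(\{r\geq a\})$. If $\eps_0$ is small, $r^{\gamma'-2}$ is superharmonic for $\tilde\omega$ on $\{r\geq1\}$. This gives the bound on $\tilde F$. Since $2(\gamma-2)\leq\gamma'-2$, the function $\Delta_0\tilde\phi$ is then bounded in $C^k_{\gamma'-2}$, and \eqref{improve} gives the bound on $\tilde\phi$.
\end{proof}

Fix a smooth function $\chi$ on $Y$, equal to $1$ on $B_4$ and to $0$ outside $B_8$. We decrease $\eps_0$ so that $N_R(\phi)\leq\eps_0$ also implies
\begin{equation}\label{cutoff}
\omega_0+dd^c(\chi\tilde\phi)\geq\tfrac12\omega_0\qquad\text{on }\{r\geq1\}.
\end{equation}

\subsubsection{Closedness}
The next proposition is the main estimate of the paper.

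\begin{prop}\label{key}
There is $R_1\geq2r_0$ such that for every solution of \eqref{path} and every $R\geq R_1$,
\[
N_R(\phi)\leq\eps_0\quad\Longrightarrow\quad N_{R/2}(\phi)\leq\eps_0 .
\]
\end{prop}

\begin{proof}
Suppose not. Then there are solutions $(t_i,\phi_i)$ and radii $R_i\to\infty$ with
\[
N_{R_i}(\phi_i)\leq\eps_0<N_{R_i/2}(\phi_i).
\]
We drop the index. Constants $C$ do not depend on $i$, and limits are taken as $i\to\infty$. By Lemma \ref{exterior}, after passing to a subsequence, $\tilde\phi\to\phi_\infty$ and $\tilde F\to F_\infty$ smoothly on compact subsets of $\{r>1\}$. Put
\[
D=\{r\leq2R\}\subset M,\qquad G=F-t\zeta,\qquad \Phi=\phi+P-\ell,\qquad f=\omega_\phi^n/\mu_0,\qquad\tilde f=f\circ\delta_R .
\]
The function $\Phi$ is smooth on $M$, and $\omega_\phi=\kappa+dd^c\Phi$. Near $\partial D$ we have $|\nabla^k\phi|\leq CR^{2-k}$ for $k\leq2$, and $|F|\leq C$. So Stokes' theorem gives
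\begin{equation}\label{mass}
\int_D\omega_\phi^n+\int_D\omega_\phi\wedge\omega^{n-1}\leq CR^{2n},\qquad\int_D\kappa\wedge\omega_\phi^{n-1}\leq CR^{2n-2}.
\end{equation}

\medskip
\noindent\emph{Step 1: rough bounds on the volume form.}
By \eqref{path} and Lemma \ref{psi}, the function $F+t\psi$ is $\Delta_\phi$-subharmonic. It is at most $C\log R$ on $\partial D$. Hence
\begin{equation}\label{upper}
e^F\leq R^C(1+e^{-\psi})\qquad\text{on }D.
\end{equation}
We have $f^p\mu_0=e^{pF-(p-1)\zeta}\omega^n$, and small powers of $e^{-\zeta}$ are locally integrable. So Lemma \ref{psi}(2) and H\"older's inequality give a fixed $p_0>1$ such that
\begin{equation}\label{lp}
\|\tilde f\|_{L^1(B_2)}\leq C,\qquad\|\tilde f\|_{L^{p_0}(B_2)}\leq R^C .
\end{equation}
Here the first bound is \eqref{mass}, and all norms on $Y$ refer to $\mu_0$.

By \eqref{zeta}, the function $G$ is $\Delta_\phi$-harmonic on $M\setminus E$. Choose $A$ with $Aa_j>|b_j|$ for all $j$. Then $\pm G+A\ell$ are subharmonic on $D\setminus E$ and tend to $-\infty$ at $E$. On $\{r\geq r_0\}$ we have $G=F$, and $\ell$ is affine in $\log r$. The maximum principle therefore gives
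\begin{equation}\label{twosided}
|\tilde F|\leq C+C\log(2/r)\qquad\text{on }\{r_0/R\leq r\leq2\}.
\end{equation}

\medskip
\noindent\emph{Step 2: comparison with the cone.}
Fix $s\geq2$ and $1<p\leq p_0$. On $B_s\setminus\tilde\Sigma$, where $\tilde\Sigma=\delta_R^{-1}\Sigma$, consider the psh functions
\[
U=R^{-2}(P+\phi)\circ\delta_R,\qquad\tilde\ell=R^{-2}\big(\ell\circ\delta_R-\ell|_{r=sR}\big)\leq0 .
\]
We have $(dd^cU)^n=\tilde f\mu_0$, and $U=r^2+\tilde\phi$ for $r\geq r_0/R$. Both $U$ and $\tilde\ell$ tend to $-\infty$ at $\tilde\Sigma$, and their difference is bounded. We claim that
\begin{equation}\label{compare}
\tilde\ell+\min_{r=s}\tilde\phi-d\ \leq\ U-r^2\ \leq\ \max_{r=s}\tilde\phi+d,\qquad d=C_{s,p}\|\tilde f-1\|_{L^p(B_s)}^{1/n}.
\end{equation}
Let $w$ be given by Lemma \ref{kol} for $g=|\tilde f-1|$, so that $-d\leq w\leq0$. For $\eta>0$, consider the two pairs
\[
(V,W)=\big((1+\eta)(r^2+w+\tilde\ell),\,U\big)\qquad\text{and}\qquad(V,W)=\big((1+\eta)(U+w),\,r^2\big).
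\]
In both cases $(dd^cV)^n\geq(1+\eta)^n(dd^cW)^n>0$, and $V-W\to-\infty$ at $\tilde\Sigma$. If $c$ exceeds the boundary values of $V-W$ on $\{r=s\}$, then $\{V>W+c\}$ is relatively compact in $B_s\setminus\tilde\Sigma$. By the comparison principle \cite{BT} it has measure zero, so it is empty. Letting $\eta\to0$ proves \eqref{compare}.

Interpolating in \eqref{lp}, we can choose $p>1$ with $\|\tilde f\|_{L^p(B_2)}\leq CR$. The lower bound in \eqref{compare}, with $s=2$, then gives $\Phi\geq-CR^{2+1/n}$ on $D$. On the other hand, the psh function $P+\phi$ is at most $CR^2$ on $D$. So $\Phi\leq CR^2$ on $D\cap\{r\geq r_0\}$. The same bound holds on $\{r\leq r_0\}$ by the maximum principle, because $\tr_\omega dd^c\Phi\geq-C$ there. Thus $|\Phi|\leq CR^{5/2}$ on $D$. Integrating by parts and using \eqref{mass}, we obtain
\begin{equation}\label{energy}
\int_Dd\Phi\wedge d^c\Phi\wedge\omega_\phi^{n-1}=\int_{\partial D}\Phi\,d^c\Phi\wedge\omega_\phi^{n-1}-\int_D\Phi\,(\omega_\phi-\kappa)\wedge\omega_\phi^{n-1}\leq CR^{2n+5/2}.
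\end{equation}

\medskip
\noindent\emph{Step 3: the cohomological bound.}
Let $H=\max(-2,\min(G,2))$. We claim that
\begin{equation}\label{flux}
\int_MdH\wedge d^cH\wedge\omega_\phi^{n-1}\leq4\pi\sum_j|b_j|\int_{E_j}\omega^{n-1}=C .
\end{equation}
Let $\theta_j$ be the curvature form of the metric on $\cO(E_j)$, which has compact support. For $\eta>0$ put
\[
G_\eta=F-t\zeta_0-t\sum b_j\log\frac{|s_j|^2+\eta}{1+\eta},\qquad\Theta_{j,\eta}=\theta_j+dd^c\log(|s_j|^2+\eta)\geq\frac{\eta}{|s_j|^2+\eta}\,\theta_j .
\]
By \eqref{zeta} and \eqref{path},
\[
dd^cG_\eta\wedge\omega_\phi^{n-1}=-t\sum b_j\Theta_{j,\eta}\wedge\omega_\phi^{n-1}.
\]
The measure $\Theta_{j,\eta}\wedge\omega_\phi^{n-1}$ has total mass $2\pi\int_{E_j}\omega^{n-1}$. For fixed $\phi$, the mass of its negative part tends to zero with $\eta$. Multiply the last identity by the truncation of $G_\eta$ at $\pm2$ and integrate by parts. By Lemma \ref{decay} there is no contribution from infinity. Letting $\eta\to0$ gives \eqref{flux}, by weak lower semicontinuity. It also shows that $H\in W^{1,2}_{loc}(M)$.

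Write $\tilde H=H\circ\delta_R$. After rescaling, \eqref{flux} becomes
\begin{equation}\label{smallflux}
\int_{\{r>r_0/R\}}d\tilde H\wedge d^c\tilde H\wedge\tilde\omega^{n-1}\leq CR^{2-2n}.
\end{equation}
So $dF_\infty=0$ wherever $|F_\infty|<2$. Since $F_\infty$ tends to zero at infinity, it vanishes on $\{r>1\}$.

Now fix an annulus $\mathcal A=\{a<r<2\}$ with $0<a<1$. We have $|d\tilde H|_{\omega_0}^2\leq|d\tilde H|^2_{\tilde\omega}\,\tr_{\omega_0}\tilde\omega$, and $\mu_0\leq e^2\tilde\omega^n$ where $d\tilde H\neq0$. The Cauchy--Schwarz inequality, with \eqref{mass} and \eqref{smallflux}, gives
\[
\int_{\mathcal A}|d\tilde H|_{\omega_0}\,\mu_0\leq CR^{1-n}.
\]
Also $\tilde H\to0$ uniformly on $\{3/2<r<2\}$. By the Poincar\'e inequality for $\omega_0$, we get $\tilde H\to0$ in $L^1(\mathcal A)$. Since $a$ is arbitrary,
\begin{equation}\label{inmeasure}
\tilde F\to0\quad\text{and}\quad\tilde f\to1\qquad\text{in measure on }B_2 .
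\end{equation}

\medskip
\noindent\emph{Step 4: no volume concentrates at the vertex.}
Let $T=\max(H-1,0)$, which takes values in $[0,1]$. For large $i$ it vanishes near $\partial D$, because $F_\infty=0$. Therefore
\[
\int_DT^2\omega_\phi^n=\int_DT^2\kappa\wedge\omega_\phi^{n-1}-2\int_DT\,dT\wedge d^c\Phi\wedge\omega_\phi^{n-1}.
\]
By \eqref{mass}, \eqref{energy}, \eqref{flux} and the Cauchy--Schwarz inequality,
\[
\int_{D\cap\{G\geq2\}}\omega_\phi^n\leq CR^{2n-2}+CR^{n+5/4}\leq CR^{2n-3/4}.
\]
The last inequality uses $n\geq2$. On $\{G<2\}\cap\{r\geq r_0\}$ we have $f<e^2$. On $\{G<2\}\cap\{r\leq r_0\}$ we have $\omega_\phi^n\leq e^2(1+e^\zeta)\omega^n$, so this set has bounded $\omega_\phi$-volume. It follows that the function $g=\tilde f\,\mathbf 1_{\{\tilde f>e^2\}}$ satisfies
\[
\|g\|_{L^1(B_2)}\leq CR^{-3/4}.
\]
Interpolating with the second bound in \eqref{lp}, we find $p>1$ with $\|g\|_{L^p(B_2)}\to0$. The function $\tilde f-g$ is bounded. Together with \eqref{inmeasure} and $F_\infty=0$, this gives
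\begin{equation}\label{lpconv}
\tilde f\to1\qquad\text{in }L^p(B_s)\text{ for every }s .
\end{equation}

\medskip
\noindent\emph{Step 5: uniform convergence.}
Since $F_\infty=0$, we have $\Delta_0\phi_\infty=Q(dd^c\phi_\infty)\in C^\infty_{2\gamma'-4}$ on the end. By \eqref{improve}, $\phi_\infty$ tends to a constant at infinity. Subtracting this constant from $\tilde\phi$, we may assume that it is zero. For fixed $s$, the function $\tilde\ell$ tends to zero locally uniformly on $B_s\setminus\{o\}$. Use \eqref{lpconv} in \eqref{compare}, and let first $i\to\infty$ and then $s\to\infty$. We obtain
\begin{equation}\label{c0}
\tilde\phi\to0\qquad\text{locally uniformly on }Y\setminus\{o\}.
\end{equation}

We claim that $\tilde F\to0$ locally uniformly as well. Otherwise, along a subsequence, $\pm\tilde F(x_i)\geq3\sigma>0$ for a fixed sign and points $x_i\to x\neq o$. Take holomorphic coordinates $z$ near $x$ with $dd^c|z|^2\leq\omega_0$, and balls $\{|z-x_i|<b\}$ of a fixed small radius. By \eqref{twosided} and Lemma \ref{exterior}, $|\tilde F|\leq C_1$ on these balls. Put
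\[
u=\pm\tilde F-\sigma-K\big(\tilde\phi+|z-x_i|^2\big),\qquad K=C_1/b^2 .
\]
By \eqref{c0}, for large $i$ we have $u(x_i)\geq\sigma$, and $u<0$ on the boundary of the ball. Moreover
\[
\Delta_{\tilde\omega}u=-K\big(n-\tr_{\tilde\omega}\omega_0+\tr_{\tilde\omega}dd^c|z|^2\big)\geq-Kn .
\]
The determinant of the coefficients of $\Delta_{\tilde\omega}$ is bounded below, since $\tilde F\leq C_1$. The Alexandrov maximum principle \cite[Theorem 9.1]{GT}, applied on $\{u>0\}$, shows that the measure of this set is bounded below independently of $i$. But $\pm\tilde F\geq\sigma/2$ on it for large $i$. This contradicts \eqref{inmeasure} and $F_\infty=0$.

\medskip
\noindent\emph{Step 6: smooth convergence.}
Near any point of $Y\setminus\{o\}$, choose holomorphic coordinates in which $\det((r^2)_{j\bar k})=1$. This is possible because $\mu_0=|\Omega|^{2/m}$. The function $u=r^2+\tilde\phi$ satisfies $\log\det(u_{j\bar k})=\tilde F$ and $u^{j\bar k}\tilde F_{j\bar k}=0$. By Step 5 and Theorem \ref{local}(1), it is locally bounded in $W^{2,p}$ for every $p$. The trace of the inverse of $(u_{j\bar k})$ is at most $Ce^{-\tilde F}(\sum u_{j\bar j})^{n-1}$, so it too is locally bounded in every $L^p$. By Theorem \ref{local}(2) and the remark following it, all derivatives of $\tilde\phi$ are locally bounded. Hence $\tilde\phi\to0$ smoothly on compact subsets of $Y\setminus\{o\}$.

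Finally,
\[
N_{R/2}(\phi)=2^{2-\gamma}\sup_{s\geq1/2}s^{-\gamma}[\tilde\phi]_s .
\]
By Lemma \ref{exterior}, $s^{-\gamma}[\tilde\phi]_s\leq Cs^{\gamma'-\gamma}$ for $s\geq2$. On bounded intervals of $s$ we have just shown that $[\tilde\phi]_s\to0$. So $N_{R/2}(\phi)\to0$, a contradiction.
\end{proof}

\begin{prop}\label{closed}
The set of solutions $(t,\phi)$ of \eqref{path} is compact in $[0,1]\times\cH$.
\end{prop}

\begin{proof}
A given solution satisfies $N_{2^kR_1}(\phi)\leq\eps_0$ for large $k$. Applying Proposition \ref{key} $k$ times gives $N_{R_1}(\phi)\leq\eps_0$. So Lemma \ref{exterior} controls all solutions on $\{r\geq2R_1\}$. As in \eqref{upper}, we have $e^F\leq C(1+e^{-\psi})$ on $\{r\leq8R_1\}$. By Lemma \ref{psi}(2), the integral of $Fe^F$ over this set is bounded.

Choose a K\"ahler form $\overline\omega$ on $\overline M$ equal to $\omega$ on $\{r\leq9R_1\}$. Let $\overline\phi=(\chi\circ\delta_{R_1}^{-1})\phi$, extended by zero. By \eqref{cutoff} it is a K\"ahler potential for $\overline\omega$. Its log volume ratio $\overline F$ satisfies
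\[
\Delta_{\overline\phi}\overline F=\overline f+\tr_{\overline\phi}(t\rho),
\]
where $\overline f$ is supported in $\{4R_1\leq r\leq8R_1\}$ and is uniformly bounded. The entropy of $\overline\phi$ is bounded. Theorem \ref{cc} now gives $C^{-1}\omega\leq\omega_\phi\leq C\omega$ on $\{r\leq4R_1\}$, and bounds of all orders follow. Thus the solutions are bounded in $C^5_{\gamma'}/\R$ and satisfy $\omega_\phi\geq C^{-1}\omega$. The inclusion $C^5_{\gamma'}\subset C^{4,\alpha}_\gamma$ is compact, which finishes the proof.
\end{proof}

\subsubsection{The degree}
Let $\cB=C^{2,\alpha}_{\gamma-2}$. The map $\phi\mapsto F=\log(\omega_\phi^n/\omega^n)$ from $\cH$ to $\cB$ is smooth, with derivative $\Delta_\phi$. By Lemma \ref{linear}(1) it is a local diffeomorphism.

It is also injective. The difference $u$ of two potentials with the same $F$ solves a linear elliptic equation $a^{j\bar k}u_{j\bar k}=0$, whose coefficients differ from those of $\Delta_0$ by an element of $C^{2,\alpha}_{\gamma-2}$. Hence $\Delta_0u\in C^{2,\alpha}_{2\gamma-4}$ on the end. By \eqref{improve}, $u$ tends to a constant at infinity, and by the maximum principle it is constant.

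So we may regard $\phi$ as a smooth function of $F$, defined on an open set $\mathcal U\subset\cB$. Using Lemma \ref{linear}(2), define
\[
\mathcal T:\mathcal U\to C^{4,\alpha}_{\gamma'-2}\subset\cB,\qquad\mathcal T(F)=\Delta_\phi^{-1}(\tr_\phi\rho).
\]
The first map is smooth and the inclusion is compact. So $\mathcal T$ is compact on a small ball around each point of $\mathcal U$. The solutions of \eqref{path} are exactly the solutions of $F=t\,\mathcal T(F)$. By Proposition \ref{closed}, they all lie in a finite union $\mathcal V$ of such balls, with $\overline{\mathcal V}\subset\mathcal U$. In particular $0\in\mathcal V$. The homotopy invariance of the Leray--Schauder degree \cite{De} gives
\begin{equation}\label{degree}
\deg(I-\mathcal T,\mathcal V,0)=\deg(I,\mathcal V,0)=1 .
\end{equation}
Hence \eqref{path} has a solution at $t=1$. With Lemma \ref{decay}, this proves the existence part of Theorem \ref{main3}.

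\subsection{Uniqueness}
The usual route to uniqueness is the convexity of the $\mathcal K$-energy along geodesics. On ALE manifolds it has been carried out by Yao \cite{Y} under a sign condition on the Ricci curvature. Here we need only the second variation at a solution, because \eqref{degree} counts the solutions.

\begin{lemma}\label{index}
At a fixed point $F$ of $\mathcal T$, the derivative $D\mathcal T$ has no real eigenvalue $\lambda\geq1$.
\end{lemma}

\begin{proof}
All operators in this proof refer to the scalar-flat metric $\omega_\phi$. Write an eigenvector as $\Delta v$, with $v\in C^{4,\alpha}_\gamma$. Differentiating $\Delta_\phi\mathcal T=\tr_\phi\rho$ and using $\Ric=\rho-dd^cF$, we obtain
\begin{equation}\label{eigen}
\lambda\Delta^2v+\langle\Ric,dd^cv\rangle=0 .
\end{equation}
By elliptic regularity, $v\in C^\infty_\gamma$.

We first improve the decay of $v$. By Lemma \ref{decay}, $\Ric\in C^\infty_{-2-\beta}$ for all $\beta<2n-2$. Hence $\langle\Ric,dd^cv\rangle\in C^\infty_{-2n-1/2}$. As the scalar curvature vanishes, $\langle\Ric,dd^cv\rangle\,\omega_\phi^n$ is a constant multiple of $\Ric\wedge dd^cv\wedge\omega_\phi^{n-2}$. Its integral is zero by Stokes' theorem. Lemma \ref{linear}(3) and the maximum principle now give $\Delta v\in C^\infty_{3/2-2n}$. By Lemma \ref{linear}(2) and (1), after adding a constant, $v\in C^\infty_{7/2-2n}$.

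Let $\cD v=\bar\partial\nabla^{1,0}v$. On a scalar-flat K\"ahler manifold the Lichnerowicz operator is given by $\cD^*\cD v=\Delta^2v+\langle\Ric,dd^cv\rangle$. Multiply \eqref{eigen} by $v$ and integrate by parts. The boundary terms are $O(r^{3-2n})$, so
\[
(\lambda-1)\int_M|\Delta v|^2\,\omega_\phi^n+\int_M|\cD v|^2\,\omega_\phi^n=0 .
\]
Thus $\cD v=0$, and $\xi=J\nabla v$ is a Killing field. Both $\xi$ and $\nabla\xi$ tend to zero at infinity.

The curvature of a cone vanishes in the radial direction. So by Lemma \ref{decay}, $|\mathrm{Rm}(\partial_r,\cdot)|=O(r^{-3})$ for $\omega_\phi$. The Killing equation then gives $|\nabla_{\partial_r}\nabla\xi|\leq Cr^{-3}|\xi|$. Integrating twice from infinity along radial lines, we get
\[
\sup_{r\geq s}|\xi|\leq Cs^{-1}\sup_{r\geq s}|\xi|\qquad\text{for large }s .
\]
So $\xi$ vanishes on the end, and hence everywhere. Then $v$ is constant and $\Delta v=0$, a contradiction.
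\end{proof}

By Lemma \ref{index}, the operator $I-D\mathcal T$ is invertible at every fixed point. So the fixed points are isolated, and by compactness there are finitely many. The local degree at a fixed point is $(-1)^m$, where $m$ is the total multiplicity of the real eigenvalues of $D\mathcal T$ greater than $1$ \cite{De}. Again by Lemma \ref{index}, it equals $+1$. By \eqref{degree} there is exactly one fixed point. This completes the proof of Theorem \ref{main3}, and with it the proofs of Theorems \ref{main1} and \ref{main2}.

\end{document}
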